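# Null Sets in Carnot Groups: The Rank Decides Whether Pansu's Theorem Has a Converse

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Pansu's theorem, a Lipschitz map from a Carnot group to $\mathbb R^m$ is differentiable outside a null set. We determine, for every Carnot group and every $m$, whether this theorem has a converse. If $m$ is at least the rank of the group, the non-differentiability sets are exactly the null $G_{\delta\sigma}$ sets. If $m$ is smaller than the rank, a single null set contains a point of differentiability of every Lipschitz map. The first result rests on an equality between a hedging price and a measure-theoretic price, which we carry from compact sets to Borel sets by capacitability.

**Keywords:** Carnot group, Pansu's theorem, Lipschitz map, universal differentiability set, capacitability

## 1. Introduction

A set can be called small because it has measure zero, or because some Lipschitz map fails to be differentiable at each of its points. Rademacher's theorem says that the second kind of smallness implies the first. Pansu [14] proved the same for Carnot groups, the model spaces of sub-Riemannian geometry. We ask when the implication can be reversed.

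For maps from $\mathbb R^n$ to $\mathbb R^m$, the dividing line is $m=n$. The converse holds on the real line [22] and, when $m\ge2$, in the plane [1, 2]. Csörnyei and Jones have announced it for all $m\ge n$; see the account in [13]. It fails when $m<n$ [17, 18].

Much less is known for non-abelian Carnot groups. Pansu's theorem has a converse for *measures* [6]: each singular measure admits a Lipschitz function that is not differentiable almost everywhere with respect to it. For *sets*, the results we know of are negative and concern real-valued functions. They cover Heisenberg groups [15], groups of step two [12], and a class that includes the model filiform groups [16]. To our knowledge, the question was open for $m\geq2$ in every non-abelian group, and for $m=1$ in general groups of higher step.

We settle it for all Carnot groups and all $m$. The answer depends only on the rank $r$ of the group, which is the dimension of its horizontal layer. For $m\ge r$, a set is the non-differentiability set of a Lipschitz map into $\mathbb R^m$ if and only if it is a null $G_{\delta\sigma}$ set (Theorem 12). For $m<r$, there is a null set in which every such map has a point of differentiability (Theorem 16).

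Our route to the first result comes from T'Joens and De Bock [20]. They identify an infimum over hedging prices with a supremum over measures, first on a domain where compactness is available and then, by Choquet's theorem, on Borel-measurable variables. Here Lipschitz maps take the place of their supermartingales, and matrix-valued measures with finite divergence take the place of their probability measures. The main difficulty is to show that our hedging price is a capacity.

The central arguments are in the main text. All remaining proofs are in the appendix.

## 2. Lipschitz Maps on Carnot Groups

A *Carnot group* $\mathbb G$ is a connected, simply connected Lie group whose Lie algebra has a decomposition $V_1\oplus\dots\oplus V_s$ with $[V_1,V_i]=V_{i+1}$ and $V_{s+1}=\{0\}$; see [11]. Its *rank* is $r:=\dim V_1$, and its homogeneous dimension is $Q:=\sum_i i\dim V_i$.

We use exponential coordinates. The identity is then $0$, and Lebesgue measure, written $\operatorname{vol}$, is a bi-invariant Haar measure. The terms "null" and "a.e." refer to this measure unless another is named.

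Fix a basis $X_1,\dots,X_r$ of $V_1$, viewed as left-invariant vector fields, and let $d$ be the corresponding Carnot–Carathéodory distance. It is geodesic, left-invariant and homogeneous under the dilations of $\mathbb G$. Closed balls are compact, and open balls satisfy $\operatorname{vol}B(x,\rho)=\rho^Q\operatorname{vol}B(0,1)$. We write $\kappa B$ for the ball concentric with $B$ and with $\kappa$ times its radius. The projection $\Pi\colon\mathbb G\to\mathbb R^r$ onto the first layer is a homomorphism, and it maps $B(0,\rho)$ onto the Euclidean ball of radius $\rho$.

For matrices, $\langle A,B\rangle:=\operatorname{tr}A^{T}B$, $|A|$ is the associated norm, and $\|A\|$ is the operator norm. A map $f\colon\mathbb G\to\mathbb R^m$ is *(Pansu) differentiable* at $x$, with derivative $A\in\mathbb R^{m\times r}$, if
$$f(y)=f(x)+A\,\Pi(x^{-1}y)+o(d(x,y)).$$
We let $N(f)$ be the set of points where $f$ is not differentiable. For Lipschitz $f$, put
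$$\operatorname{nd}(f,x):=\min_A\ \limsup_{y\to x}\frac{|f(y)-f(x)-A\,\Pi(x^{-1}y)|}{d(x,y)}.$$
This is a seminorm in $f$. It is at most $\operatorname{Lip}f$, and it is positive exactly when $x\in N(f)$.

We write $Df:=(X_jf_i)_{ij}$. For open $W$, we let $d_W:=\min\{1,\operatorname{dist}(\cdot,W^c)\}$, with $d_{\mathbb G}:=1$. The following facts are standard.

- **L1.** A continuous map $f$ is Lipschitz if and only if its distributional derivative $Df$ is bounded. In that case $\operatorname{Lip}f=\operatorname{ess\,sup}\|Df\|$, and $f$ is differentiable a.e. with derivative $Df$ [14].
- **L2.** If $f$ is smooth on $B=B(x,\rho)$, it is differentiable there, and $|f(y)-f(x)-A\Pi(x^{-1}y)|\le\rho\sup_B\|Df-A\|$ for all $y\in B$ and all $A$.
- **L3.** Let $f$ be Lipschitz, and let $\zeta_t$ be a smooth probability density supported in $B(0,t)$. The mollifications $f_t(x):=\int\zeta_t(y)f(yx)\,dy$ are smooth, converge locally uniformly to $f$ as $t\to0$, and satisfy $Df_t=(Df)_t$.
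- **L4.** If uniformly Lipschitz maps converge locally uniformly, their derivatives converge weakly*. Closed convex constraints on the derivative therefore pass to the limit.
- **L5.** If $|g|\le Cd_W^2$, then $g$ has derivative zero at every point outside $W$. If $g$ is also locally Lipschitz on $W$ with bounded derivative, then $g$ is Lipschitz. (Multiply by $\min\{1,(kd_W-1)^+\}$ and let $k\to\infty$.)

A *tolerance on* an open set $W$ is a continuous function $\tau\colon\mathbb G\to[0,1]$ with $\{\tau>0\}=W$. We will often combine maps in the following way.

**Lemma 1.** *Let $u,w_1,w_2,\dots$ be uniformly Lipschitz, and let $\tau$ be a tolerance on $W$. Let $\phi_p\ge0$ be Lipschitz functions that vanish outside compact sets $C_p\subseteq W$ and satisfy $\sum_p\phi_p\le1$. Suppose that*
$$(1+\operatorname{Lip}\phi_p)\,|w_p-u|\le2^{-p}\tau\quad\text{on }C_p.\tag{1}$$
*Then $v:=u+\sum_p\phi_p(w_p-u)$ is Lipschitz, $|v-u|\le\tau$, and*
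$$\Big|Dv-\Big(1-\sum_p\phi_p\Big)Du-\sum_p\phi_pDw_p\Big|\le\tau\quad\text{a.e.}$$

**Proof.** Apply the product rule to the partial sums. By (1), the terms that contain $D\phi_p$ contribute at most $\tau$ in total. The partial sums converge uniformly, and their derivatives converge boundedly a.e. ∎

## 3. Two Types of Price for a Set

### 3.1. The Hedging Price

Let $L$ be the set of symmetric positive semidefinite $r\times r$ matrices with trace at most one, and let $K\subseteq L$ consist of those with trace one. Then $K$ is the convex hull of the projections $ee^T$ with $|e|=1$, and $L$ is the convex hull of $K\cup\{0\}$. We have $|P|\le1$ on $L$ and $|P|\ge r^{-1/2}$ on $K$. The closed $\epsilon$-neighbourhoods of these sets for $|\cdot|$ are denoted by $K^\epsilon$ and $L^\epsilon$.

An *$\epsilon$-hedge* is a pair $(v,U)$, with $v\colon\mathbb G\to\mathbb R^r$ Lipschitz and $U$ open, such that
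$$|v|\le\epsilon,\qquad Dv\in L^\epsilon\ \text{ a.e.},\qquad Dv\in K^\epsilon\ \text{ a.e. on }U.$$
It is a hedge *for* $E$ if $E\subseteq U$. When $\epsilon$ is small, such a map is nearly zero although its derivative has definite size near $E$. The *hedging price* of any $E\subseteq\mathbb G$ is
$$\gamma_{\mathrm H}(E):=\inf\{\epsilon>0:\text{there is an $\epsilon$-hedge for }E\}.$$
Taking $v=0$ shows that $\gamma_{\mathrm H}\le1$.

### 3.2. The Measure-Theoretic Price

A *flux* is a finite $\mathbb R^{r\times r}$-valued Borel measure $T=\vec T\,|T|$ for which there is a finite $\mathbb R^r$-valued measure $\operatorname{div}T$ with
$$\int\langle Dv,\vec T\rangle\,d|T|=-\int v\cdot d\operatorname{div}T\tag{2}$$
for all $v\in C_c^\infty(\mathbb G;\mathbb R^r)$. Using dilates of a cut-off function, one extends (2) to bounded smooth $v$ with bounded $Dv$.

Put $\lambda_T:=\min_{|e|=1}e^T\vec Te$. The minimum of $\langle P,\vec T\rangle$ is then $\lambda_T$ over $P\in K$, and $-\lambda_T^-$ over $P\in L$. The *measure-theoretic price* of a Borel set $E$ is
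$$\gamma_{\mathrm M}(E):=\sup_T\Big(\int_E\lambda_T^+\,d|T|-\int_{\mathbb G}\lambda_T^-\,d|T|\Big),$$
where $T$ ranges over the fluxes with $|T|(\mathbb G)+|\operatorname{div}T|(\mathbb G)\le1$.

This price can be computed on null sets. The result we need is due to De Philippis and Rindler [7] in Euclidean space and, in the language of horizontal normal currents, to De Philippis, Marchese, Merlo, Pinamonti and Rindler [6] in Carnot groups. Appendix A.1 proves this formulation by their method.

**Theorem 2** ([6, 7]). *For any flux $T$ and any null Borel set $E$, we have $\det\vec T=0$ at $|T|$-almost every point of $E$.*

Where $\vec T$ is singular, $\lambda_T\le0$. Hence $\gamma_{\mathrm M}$ vanishes on null Borel sets.

## 4. An Equality for Borel Sets

We want to transfer this information to the hedging price. For compact sets, a separation argument suffices.

**Proposition 3.** *For any Borel set $E$, $\gamma_{\mathrm M}(E)\le\gamma_{\mathrm H}(E)$. Equality holds if $E$ is compact.*

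**Proof.** Let $(v,U)$ be an $\epsilon$-hedge for $E$, and let $T$ be a flux as in the definition of $\gamma_{\mathrm M}$. By L3, we have $|v_t|\le\epsilon$ and, at every point,
$$\liminf_{t\to0}\langle Dv_t,\vec T\rangle\ge\mathbb I_E\lambda_T^+-\lambda_T^--\epsilon,$$
where $\mathbb I_E$ is the indicator of $E$. Equation (2) and Fatou's lemma give $\gamma_{\mathrm M}(E)\le\epsilon$.

Now let $E$ be compact. Give $C_0(\mathbb G;\mathbb R^r)\times C_0(\mathbb G;\mathbb R^{r\times r})$ the maximum of the two supremum norms. Let $\mathcal S$ be the subspace of pairs $(v,Dv)$ with $v\in C_c^\infty$. Let $\mathcal C$ be the non-empty convex set of pairs $(0,H)$ with $H\in L$ everywhere and $H\in K$ on $E$.

Put $a:=\operatorname{dist}(\mathcal S,\mathcal C)$. Since $Dv$ is continuous, any element of $\mathcal S$ at distance less than $\epsilon$ from $\mathcal C$ gives an $\epsilon$-hedge for $E$. So $\gamma_{\mathrm H}(E)\le a$, and we may assume that $a>0$.

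The Hahn–Banach theorem gives a functional of norm one that vanishes on $\mathcal S$ and is at least $a$ on $\mathcal C$. It is represented by a pair of measures $(\sigma,T)$ with $|\sigma|(\mathbb G)+|T|(\mathbb G)=1$. Its vanishing on $\mathcal S$ says that $T$ is a flux with divergence $\sigma$.

Choose a Borel map $H\colon\mathbb G\to K$ with $\langle H,\vec T\rangle=\lambda_T$. By Lusin's theorem and projection onto $K$, it is the $|T|$-a.e. limit of continuous maps $H_p\colon\mathbb G\to K$. Choose also $\chi_p\in C_c(\mathbb G;[0,1])$, equal to one on $E$, that converge $|T|$-a.e. to the indicator of $E\cup\{\lambda_T<0\}$. Then $(0,\chi_pH_p)\in\mathcal C$, and therefore
$$a\le\lim_p\int\langle\chi_pH_p,\vec T\rangle\,d|T|=\int_E\lambda_T^+\,d|T|-\int\lambda_T^-\,d|T|\le\gamma_{\mathrm M}(E).\qquad∎$$

To go beyond compact sets, we need $\gamma_{\mathrm H}$ to be continuous along increasing sequences. A limit of hedges does not directly provide this, because their open sets may shrink. We will instead mix the hedges with weights that depend on the point. It is essential that the bounds in part (i) below do not depend on the sets $U_p$.

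**Lemma 4.** *Let $W,U_1,U_2,\dots$ be open and let $\eta\in(0,1)$. There are functions $\phi_p\ge0$ such that:*

1. *$\phi_p$ is $p^2$-Lipschitz and vanishes outside the compact set $W_p:=\{d(0,\cdot)\le p\}\cap\{d_W\ge1/p\}$;*
2. *$\sum_p\phi_p\le1$, with equality on an open set $O$ that satisfies $W\cap\liminf_pU_p\subseteq O\subseteq W$;*
3. *$\sum_p\phi_p\mathbb I_{U_p^c}\le\eta$.*

**Proof.** Choose pairwise disjoint infinite sets $I_{j,l}\subseteq\{j,j+1,\dots\}$ for $j,l\ge1$. Fix $j$ and put $E_j:=W\cap\bigcap_{p\ge j}U_p$. We define open sets
$$W=G_{j,1}\supseteq G_{j,2}\supseteq\dots\supseteq E_j$$
recursively. Given $G=G_{j,l}$, enumerate $I_{j,l}$ as $p_1<p_2<\cdots$ and let
$$\theta_a:=\min\{1,(a\,d_G-1)^+,(a-d(0,\cdot))^+\},\qquad\psi_{p_a}:=\theta_a-\theta_{a-1}.$$
Since $a\le p_a$, each $\psi_p$ with $p\in I_{j,l}$ is non-negative, is $2p$-Lipschitz, and vanishes outside $W_p$. These functions sum to $\mathbb I_G$, and the sum is locally finite in $G$.

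Let $G_{j,l+1}$ be the interior of
$$\{x\in G:\psi_p(x)\mathbb I_{U_p^c}(x)=0\text{ for all }p\in I_{j,l}\}.$$
It contains $E_j$, by local finiteness and because each $U_p$ with $p\ge j$ is a neighbourhood of $E_j$. By construction,
$$\sum_{p\in I_{j,l}}\psi_p\mathbb I_{U_p^c}\le\mathbb I_{G_{j,l}\setminus G_{j,l+1}}.$$

Put $b_p:=\eta2^{-j}\psi_p$ for $p\in I_{j,l}$, and $b_p:=0$ for unused indices. Summing the last inequality over $l$ and then over $j$ gives $\sum_pb_p\mathbb I_{U_p^c}\le\eta$. On the other hand, $\sum_pb_p=\infty$ on every $E_j$.

Finally, let $s_p:=\min\{1,b_1+\dots+b_p\}$, with $s_0:=0$, and put
$$\phi_p:=s_p-s_{p-1},\qquad O:=\Big\{\sum_pb_p>1\Big\}.$$
The three properties follow because $0\le\phi_p\le b_p$ and $\operatorname{Lip}b_p\le p$. ∎

**Lemma 5.** *Let $(w_p,U_p)$ be $\epsilon$-hedges with $w_p\to u$ locally uniformly. Let $W$ be open and let $\delta\in(0,1)$. There is an $(\epsilon+\delta)$-hedge $(v,O)$ with*
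$$W\cap\liminf_pU_p\subseteq O\subseteq W\quad\text{and}\quad|v-u|\le\delta d_W^2.$$
*If $(u,U)$ is an $\epsilon$-hedge, then $(v,U\cup O)$ is also an $(\epsilon+\delta)$-hedge.*

**Proof.** By L4, $|u|\le\epsilon$ and $Du\in L^\epsilon$ a.e. Put $\tau:=\frac\delta2d_W^2$. First pass to a subsequence for which $(1+p^2)|w_p-u|\le2^{-p}\tau$ on $W_p$. This can only enlarge $\liminf_pU_p$. Then apply Lemma 4 to that subsequence, with $\eta=\delta/4$, and define $v$ by Lemma 1.

At a.e. point, $Dv$ is within $\delta/2$ of a convex combination of elements of $L^\epsilon$. At a.e. point of $O$ or $U$, the elements that lie outside $K^\epsilon$ have total weight at most $\eta$. Each of them is within distance $2$ of $K^\epsilon$, so $Dv\in K^{\epsilon+\delta}$ there. ∎

A *capacity* on a Polish space is a map $\gamma$ from its subsets to $[0,\infty]$ with the following properties [10, Definition 30.1]:

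- **C1.** $\gamma$ is monotone.
- **C2.** $\gamma(\bigcup_pE_p)=\sup_p\gamma(E_p)$ whenever $E_1\subseteq E_2\subseteq\cdots$.
- **C3.** Every compact set $F$ has $\gamma(F)<\infty$ and $\gamma(F)=\inf\{\gamma(U):U\supseteq F\text{ open}\}$.

**Proposition 6.** *The hedging price is a capacity.*

**Proof.** C1 and C3 follow from the definition. For C2, take $\epsilon>\sup_p\gamma_{\mathrm H}(E_p)$ and an $\epsilon$-hedge $(w_p,U_p)$ for each $E_p$. By the Arzelà–Ascoli theorem, a subsequence of $(w_p)$ converges locally uniformly. Since $\bigcup_pE_p\subseteq\liminf_pU_p$, Lemma 5 with $W=\mathbb G$ gives $\gamma_{\mathrm H}(\bigcup_pE_p)\le\epsilon+\delta$ for every $\delta\in(0,1)$. ∎

**Theorem 7** (Choquet; [10, Theorem 30.13]). *For any capacity $\gamma$ on a Polish space and any Borel set $E$, we have $\gamma(E)=\sup\{\gamma(F):F\subseteq E\text{ compact}\}$.*

We can now identify the two prices.

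**Theorem 8.** *For any Borel set $E$, $\gamma_{\mathrm H}(E)=\gamma_{\mathrm M}(E)$. In particular, every null set has an $\epsilon$-hedge for every $\epsilon>0$.*

**Proof.** With $F$ ranging over the compact subsets of $E$, Propositions 3 and 6 and Theorem 7 give
$$\gamma_{\mathrm H}(E)=\sup_F\gamma_{\mathrm H}(F)=\sup_F\gamma_{\mathrm M}(F)\le\gamma_{\mathrm M}(E)\le\gamma_{\mathrm H}(E).$$
Every null set lies in a null Borel set, so the second statement follows from Theorem 2. ∎

## 5. A Converse for $m\ge r$

We will use hedges to change the derivative of a map infinitely often near a given null set. To obtain exactly the prescribed non-differentiability set, the hedges must be differentiable everywhere. Appendix A.2 derives this improvement from Theorem 8 and Lemma 5.

**Proposition 9.** *Let $\tau$ be a tolerance on $W$, let $E\subseteq W$ be null, and let $\epsilon\in(0,1)$. There is an $\epsilon$-hedge $(z,O)$ with $E\subseteq O\subseteq W$ and $|z|\le\tau$, such that $z$ is differentiable everywhere and smooth on $O$.*

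We cannot choose which element of $K$ the derivative of a hedge is close to. We therefore need a rule that keeps derivatives bounded, and prevents their convergence, whichever elements occur. Let $\mathcal B:=\{A\in\mathbb R^{r\times r}:\|A\|\le1\}$ and put
$$S(A,Y):=(I-AA^T)Y-A.$$

**Lemma 10.** (i) *If $A,Y\in\mathcal B$ and $P\in L$, then $A+S(A,Y)P\in\mathcal B$.*

(ii) *There are $c_0>0$ and $Y_1,\dots,Y_q\in\mathcal B$ with the following property. For every $A\in\mathcal B$ there is an $i$ such that $|S(A',Y_i)P|\ge c_0$ whenever $|A'-A|\le c_0$ and $P\in K$.*

This lemma is also proved in Appendix A.2. With it, we can treat $G_\delta$ sets.

**Proposition 11.** *Let $\theta:=c_0/(4\sqrt r)$. For any null $G_\delta$ set $E$, there is a $2$-Lipschitz map $f\colon\mathbb G\to\mathbb R^r$ with $|f|\le1$ that is differentiable outside $E$ and has $\operatorname{nd}(f,x)\ge\theta$ for all $x\in E$.*

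**Proof.** Write $E=\bigcap_{j\ge1}O_j$ with each $O_j$ open. Extend $Y_1,\dots,Y_q$ periodically to all integer indices, and put $\Lambda_j:=2-2^{-j}$.

We construct decreasing open sets $G_j\supseteq E$ and $\Lambda_j$-Lipschitz maps $f_j$ that are differentiable everywhere and smooth on $G_j$. Start with $G_0:=\mathbb G$ and $f_0:=0$.

Given $f_j$ and $G_j$, let $R_j(x)$ be the largest $\rho\in[0,2^{-j}d_{G_j}(x)]$ such that $Df_j$ has oscillation at most $2^{-j}$ on $B(x,\rho)$. Then $R_j$ is a $1$-Lipschitz tolerance on $G_j$. On $G_j$, define
$$S_j:=\Lambda_jS(Df_j/\Lambda_j,Y_j),\qquad\tau:=\frac{2^{-j-3}\min_{i\le j}R_i^2}{1+|DS_j|}.$$
The map $S_j$ is smooth and $\|S_j\|\le4$. Extended by zero, $\tau$ is a tolerance on $G_j$.

Take $(z,O)$ from Proposition 9, with this $\tau$ and $\epsilon=2^{-j-4}$. Put $G_{j+1}:=O\cap O_{j+1}$. Let $f_{j+1}:=f_j+S_jz$ on $G_j$ and $f_{j+1}:=f_j$ elsewhere. Then
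$$|f_{j+1}-f_j|\le2^{-j-1}\min_{i\le j}R_i^2.\tag{3}$$
By the product rule, at a.e. point of $G_j$ there is a $P\in L$ with
$$|Df_{j+1}-Df_j-S_jP|\le2^{-j-1}.\tag{4}$$
At every point of $G_{j+1}$, this holds with $P\in K$. Lemma 10(i), L1 and L5 now show that $f_{j+1}$ is $\Lambda_{j+1}$-Lipschitz and differentiable everywhere. It is smooth on $G_{j+1}$, which completes the recursion.

By (3), the maps $f_j$ converge to a $2$-Lipschitz map $f$ with $|f-f_j|\le2^{-j}R_j^2$. In particular, $|f|\le1$. If $x\notin E$, then $x\notin G_j$ for some $j$, so $f$ is differentiable at $x$ by L5.

Now let $x\in E$ and $\rho:=R_j(x)$. On $B(x,\rho)$ we have $R_j\le2\rho$, so L2 gives
$$|f(y)-f(x)-Df_j(x)\Pi(x^{-1}y)|\le6\cdot2^{-j}\rho\quad\text{for }y\in B(x,\rho).$$
Suppose that $\operatorname{nd}(f,x)<\theta$. Since $R_j(x)\to0$, there is then a matrix $A$ with $\|Df_j(x)-A\|\le\theta+o(1)$. Hence, from some index $J$ on, the matrices $A_j:=Df_j(x)/\Lambda_j\in\mathcal B$ are within $c_0/2$ of one another for $|\cdot|$.

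Choose $i$ for $A_J$ as in Lemma 10(ii). For $j\equiv i\pmod q$, (4) then gives $|A_{j+1}-A_j|\ge c_0-o(1)$, a contradiction. ∎

Because $\theta$ does not depend on $E$, we can add such maps together. This gives our first main result.

**Theorem 12.** *Let $\mathbb G$ be a Carnot group of rank $r$, and let $m\ge r$. A set $E\subseteq\mathbb G$ equals $N(f)$ for some Lipschitz map $f\colon\mathbb G\to\mathbb R^m$ if and only if it is a null $G_{\delta\sigma}$ set. In particular, every null set is contained in $N(f)$ for some such $f$.*

**Proof.** Let $f$ be Lipschitz. Then $N(f)$ is null by L1. Its complement is $\bigcap_k\bigcup_{j,A}F_{k,j,A}$, where $A$ ranges over the rational matrices and $F_{k,j,A}$ is the closed set of all $x$ such that
$$|f(xy)-f(x)-A\Pi y|\le d(0,y)/k\quad\text{for all }y\in B(0,1/j).$$
So $N(f)$ is a $G_{\delta\sigma}$ set.

For the converse we may take $m=r$. Write $E=\bigcup_iE_i$ with each $E_i$ a null $G_\delta$ set, and let $g_i$ be the map that Proposition 11 gives for $E_i$. Choose $\beta\in(0,1)$ with $2\beta/(1-\beta)<\theta$, and put $f:=\sum_i\beta^ig_i$.

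If $x\notin E$, then $\operatorname{nd}(f,x)\le2\sum_{i>k}\beta^i$ for every $k$, so $x\notin N(f)$. If $k$ is the first index with $x\in E_k$, then
$$\operatorname{nd}(f,x)\ge\beta^k\Big(\theta-\frac{2\beta}{1-\beta}\Big)>0.\qquad∎$$

## 6. No Converse for $m<r$

When $m<r$, every $m\times r$ matrix $M$ annihilates some unit vector $\xi$. We can then concentrate mass along the level sets of $\xi\cdot\Pi$ while barely changing the averages of $\langle M,Df\rangle$ over balls. We write $[g]_B$ for the Haar average of $g$ over $B$, and $[g]_{B,\mu}$ for its average with respect to $\mu$.

Call a smooth function $w\colon\mathbb R\to(0,\infty)$ *$\eta$-flat* if, for every bounded interval $I$,
$$e^{-\eta}c\,p\le w\le e^{\eta}c\,p\quad\text{on }I$$
for some constant $c>0$ and some continuous periodic function $p$ with mean one and period at most $\eta|I|$. The next two lemmas are proved in Appendix A.3.

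**Lemma 13.** *For any $\eta\in(0,1/2]$, there are $\eta$-flat functions $w_n^\eta$ that tend to zero a.e. as $n\to\infty$ and satisfy $\inf_n\int_Iw_n^\eta>0$ for every non-degenerate interval $I$.*

**Lemma 14.** *Let $\xi\in\mathbb R^r$ be a unit vector, let $M\in\mathbb R^{m\times r}$ satisfy $M\xi=0$, and let $\delta>0$. The following holds for all sufficiently small $\eta$. If $w$ is $\eta$-flat and $\mu$ has density $w(\xi\cdot\Pi)$, then*
$$\mu(\kappa B)\le(1+\delta)\kappa^Q\mu(B),\tag{5}$$
$$\big|[\langle M,Df\rangle]_{B,\mu}-[\langle M,Df\rangle]_B\big|\le\delta\tag{6}$$
*for all balls $B$, all $\kappa\in[1,2]$ and all $1$-Lipschitz maps $f\colon\mathbb G\to\mathbb R^m$.*

We now define the null set. Fix a countable dense set $\Xi$ of unit vectors. Enumerate the triples $(\xi,\eta,R)$ with $\xi\in\Xi$, $\eta\in\{1/2,1/3,\dots\}$ and $R\in\mathbb N$. For the $i$-th triple and any $j\ge1$, Lemma 13 lets us choose $n_0$ such that the open set
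$$B(0,R)\cap\bigcup_{n\ge n_0}\{w_n^\eta(\xi\cdot\Pi)>1\}$$
has volume at most $2^{-i-j}$. Let $H_j$ be the union of these sets over $i$. Then $E_*:=\bigcap_jH_j$ is a null $G_\delta$ set.

Fix $\xi$ and $\eta$ as above, an index $j$ and a ball $B$, and let $\mu_n$ have density $w_n^\eta(\xi\cdot\Pi)$. For large $n$, this density is at most one on $B\setminus H_j$, so $\mu_n(B\setminus H_j)\to0$ by dominated convergence. Also $\inf_n\mu_n(B)>0$, by Lemma 13 and Fubini's theorem. Therefore
$$\mu_n(B\cap H_j)>\tfrac12\mu_n(B)\quad\text{for all large }n.\tag{7}$$

From here on, let $m<r$ and let $f\colon\mathbb G\to\mathbb R^m$ be Lipschitz, scaled so that $|Df|\le1$. Call $x$ a *Lebesgue point* if $[|Df-A|^2]_{B(x,\rho)}\to0$ as $\rho\to0$ for some matrix $A$. Since Haar measure is doubling, a.e. point is a Lebesgue point.

At such a point, $f$ is differentiable with $Df(x)=A$. Indeed, the blow-ups of $f$ at $x$ are uniformly Lipschitz and vanish at $0$. By L4, each of their limits has derivative $A$ a.e., and so equals $A\Pi$.

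The next proposition says that, from a Lebesgue point, we can either enter $H_j$ at little cost or make a definite gain.

**Proposition 15.** *There is a constant $c>0$, depending only on $\mathbb G$, with the following property. Let $x$ be a Lebesgue point, $M\in\mathbb R^{m\times r}$, $j\ge1$ and $\epsilon\in(0,1)$. For every sufficiently small $\rho$, there is a Lebesgue point $y\in B(x,2\rho)$ such that, with*
$$h:=Df(y)-Df(x),\qquad e:=\sup_{0<s\le5\rho}\big[|Df-Df(x)|^2\big]_{B(y,s)},$$
*one of the following holds:*

(a) *$y\in H_j$ and $e\le\epsilon$;*

(b) *$\langle M,h\rangle+|h|^2\ge c\,(e^2+\epsilon)$.*

**Proof.** Constants denoted by $C$ or $C_1$ depend only on $\mathbb G$. We regard $h$ and $e$ as functions of $y$, and put $F:=|h|^2\le4$.

Let $\delta\in(0,1)$ be small in terms of $\mathbb G$, $M$ and $\epsilon$. Since $m<r$, there is a $\xi\in\Xi$ with $|M\xi|\le\delta$. Put $M':=M-M\xi\xi^T$, so that $M'\xi=0$. Choose $\eta\in\{1/2,1/3,\dots\}$ for $\xi$, $M'$ and $\delta$ as in Lemma 14.

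Write $B_0:=B(x,\rho)$. As $x$ is a Lebesgue point, for all small $\rho$ we have $|[\langle M',h\rangle]_{B_0}|\le\delta$ and
$$[F]_{B(y,s)}\le\epsilon/4\quad\text{whenever }y\in B_0\text{ and }\delta\rho\le s\le10\rho.\tag{8}$$
Fix such a $\rho$. By (7), there is a measure $\mu$ as in Lemma 14 with $\mu(B_0)=1$ and $\mu(B_0\cap H_j)>1/2$. Put
$$\Sigma:=\sup_{t>0}\ t\,\mu(B_0\cap\{e>t\}).$$
If $\Sigma\le\epsilon/2$, then $\mu(B_0\cap\{e>\epsilon\})\le1/2$, and some Lebesgue point satisfies (a). So suppose that $\Sigma>\epsilon/2$.

Choose $t$ such that $\Omega:=B_0\cap\{e>t\}$ has $t\mu(\Omega)\ge\Sigma/2$. Then $\epsilon/4<t<4$. For $y\in\Omega$, let $s_y$ be the largest $s\le10\rho$ with $[F]_{B(y,s)}\ge t$. By (8), $s_y<\delta\rho$. By continuity in $s$,
$$[F]_{B(y,s_y)}=t,\qquad[F]_{B(y,s)}\le t\quad\text{for }s_y\le s\le10\rho.\tag{9}$$

Vitali's covering lemma selects disjoint balls $B_i=B(y_i,s_{y_i})$ such that the balls $5B_i$ cover $\Omega$. Put $b:=\sum_i\mu(B_i)$. By (5), $\mu(\Omega)\le Cb$, and hence
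$$\epsilon/2<\Sigma\le C\,tb.\tag{10}$$
We now spread the mass of each $B_i$ uniformly over that ball:
$$\tilde\mu:=\mu|_{B_0\setminus\bigcup_iB_i}+\sum_i\frac{\mu(B_i)}{\operatorname{vol}B_i}\operatorname{vol}|_{B_i}.$$
All the balls $B_i$ lie in $(1+\delta)B_0$, and $\mu((1+\delta)B_0\setminus B_0)\le C\delta$ by (5). In particular, $\tilde\mu$ has total mass at most $2$ when $\delta$ is small. We estimate three integrals with respect to $\tilde\mu$.

First, by (6) on each $B_i$ and the bound on the annulus, $\int\langle M',h\rangle\,d\tilde\mu$ differs from $\int_{B_0}\langle M',h\rangle\,d\mu$ by at most $C(1+|M|)\delta$. By (6) on $B_0$, the latter integral has absolute value at most $2\delta$. Since $|M-M'|\le\delta$,
$$\int\langle M,h\rangle\,d\tilde\mu\ge-C(1+|M|)\delta.$$

Second, (9) gives $\int F\,d\tilde\mu\ge tb$.

Third, let $y\in B_i$ and $s\le5\rho$. The ball $B(y,s)$ lies in $B(y_i,2s)$ if $s\ge s_{y_i}$, and in $2B_i$ otherwise. So (9) shows that $e\le2^Qt+\mathcal M(F\mathbb I_{2B_i})$ on $B_i$, where $\mathcal M$ is the Hardy–Littlewood maximal operator for Haar measure. This operator is bounded on $L^2$, and both $F$ and $t$ are at most $4$. Hence
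$$[e^2]_{B_i}\le C\big(t^2+[F^2]_{2B_i}\big)\le Ct.$$
Moreover,
$$\int_{B_0}e^2\,d\mu=\int_0^42u\,\mu(B_0\cap\{e>u\})\,du\le8\Sigma.$$
Together with (10), these bounds yield $\int(e^2+\epsilon)\,d\tilde\mu\le C_1tb$.

With $c:=1/(2C_1)$, the three estimates combine to give
$$\int\Big(\langle M,h\rangle+|h|^2-c(e^2+\epsilon)\Big)d\tilde\mu\ge\frac{tb}2-C(1+|M|)\delta.$$
By (10), the right-hand side is positive if $\delta$ was chosen small enough. As $\tilde\mu$ is absolutely continuous and carried by $B(x,2\rho)$, some Lebesgue point in that ball satisfies (b). ∎

It remains to choose the matrices $M$ so that the successive derivatives converge. This leads to our second main result.

**Theorem 16.** *Let $\mathbb G$ be a Carnot group of rank $r$. For every $m<r$, each Lipschitz map $f\colon\mathbb G\to\mathbb R^m$ is differentiable at some point of the null set $E_*$. This point can be taken to be a Lebesgue point of $Df$.*

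**Proof.** We construct Lebesgue points $x_0,x_1,\dots$, starting from an arbitrary one, and write $A_k:=Df(x_k)$ and $h_k:=A_{k+1}-A_k$.

For each $i\ge1$ we keep a reference matrix $Z_{i,k}$ and a counter $n_{i,k}$, with $Z_{i,0}:=A_0$ and $n_{i,0}:=0$. If $|A_{k+1}-Z_{i,k}|>1/i$, we reset the reference matrix to $A_{k+1}$ and increase the counter by one. Otherwise both stay unchanged. Define
$$\Phi_k:=2|A_k|^2-\sum_i2^{-i}\Big(\frac{n_{i,k}}{i^2}+|A_k-Z_{i,k}|^2\Big),$$
$$M_k:=4A_k-2\sum_i2^{-i}(A_k-Z_{i,k}).$$
Then $\Phi_k\le2$ and $|M_k|\le6$. Whether or not a reset occurs, the $i$-th bracket in $\Phi_k$ increases by at most $|A_{k+1}-Z_{i,k}|^2-|A_k-Z_{i,k}|^2$. Expanding the squares gives
$$\Phi_{k+1}-\Phi_k\ge\langle M_k,h_k\rangle+|h_k|^2.\tag{11}$$

We also keep a stage number $j$, initially $1$. At step $k$, apply Proposition 15 to $x_k$, $M_k$, $j$ and $\epsilon=4^{-j}$, with a sufficiently small radius $\rho_k$ that is at most half the preceding one. This gives $x_{k+1}$ and a number $e_k$. Since $x_{k+1}$ is a Lebesgue point, $|h_k|^2\le e_k$.

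- If (a) holds, then by (11) the potential $\Phi$ decreases by at most $6\cdot2^{-j}$. We require the next radius to satisfy $\overline B(x_{k+1},4\rho_{k+1})\subseteq H_j$, and we move to stage $j+1$.
- Otherwise (b) holds, and $\Phi$ increases by at least $c(e_k^2+4^{-j})$. We remain at stage $j$.

The total decrease of $\Phi$ is at most $6$, and $\Phi\le2$. So each stage ends after finitely many steps, and $e_k\to0$. Since $\Phi$ is bounded below, each counter stays bounded. Each reference matrix is therefore eventually constant, which shows that $(A_k)$ is a Cauchy sequence. Let $A$ be its limit.

The points $x_k$ converge to a point $x$ with $d(x,x_k)\le4\rho_k$. By our choice of radii, $x$ belongs to every $H_j$, and so to $E_*$. Finally, for $\rho_{k+1}\le s\le\rho_k$, we have $B(x,s)\subseteq B(x_{k+1},5s)$, and hence
$$\big[|Df-A_k|^2\big]_{B(x,s)}\le5^Qe_k.$$
Since $e_k\to0$ and $A_k\to A$, the point $x$ is a Lebesgue point. ∎

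## 7. Relation with Earlier Work

The plan of Section 4 is that of T'Joens and De Bock [20], who credit Shafer and Vovk [19, Chapter 9] for this use of capacitability. In their setting, upward continuity of the hedging price was already available, and the continuity that takes most work is downward. For us the difficulty lies in upward continuity, which Lemma 4 provides.

The closest result to Theorem 12 in non-abelian groups is the converse for measures in [6]. Its analytic core is Theorem 2, which we use. Theorem 12 strengthens that converse in two ways: one map works for all measures carried by a given null set, and its non-differentiability set can be prescribed point by point. The passage from measures to sets is not automatic, since the result for measures holds even for $m=1$, while Theorem 16 shows that the result for sets fails for all $m<r$.

We make no claim of priority for abelian groups. There, the covering statement in Theorem 12 is the result announced by Csörnyei and Jones, building on Alberti, Csörnyei and Preiss [1, 2]. Gáspár's recent covering of Euclidean null sets by generalised strips [9] produces, through proximal maps, objects closely related to our hedges. Pulling Euclidean maps back along $\Pi$ reaches only sets with null projection. In a non-abelian group, this already excludes the null set $\exp V_1$.

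Several of our tools have Euclidean ancestors. Hedges are vector-valued relatives of the width functions of Alberti, Csörnyei and Preiss. Their localisation and smoothing, and the use of nested open sets, follow [3, 13]. An unpublished theorem of Máthé, reported in [13], compares open and Borel versions of the width for a single cone, and is similar in spirit to Theorem 8. Passing from $G_\delta$ to $G_{\delta\sigma}$ sets by summation goes back to Zahorski [22], whose nested families of sets also suggested the proof of Proposition 9.

Theorem 16 extends the existence statements of [12, 15, 16], which concern $m=1$ and particular groups, and that of Preiss and Speight [18] for $\mathbb R^n$. Finding a point of differentiability by repeatedly improving a derivative is Preiss's idea [17]. Those papers obtain the improvement by deforming curves or surfaces, a step that depends on the geometry of the group. We replace it by the change of measure in Proposition 15. In exchange, our proof does not give the bounds on Hausdorff dimension available in [18]. The weights in Lemma 13 are classical Riesz products, and our choice of $M_k$ is in the spirit of Blackwell's approachability [4] and defensive forecasting [21].

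## 8. Conclusion

By Theorems 12 and 16, Pansu's theorem for maps from a Carnot group to $\mathbb R^m$ has a converse precisely when $m$ is at least the rank of the group. The step, the topological dimension and the homogeneous dimension play no part in the answer.

We have not settled the corresponding question for non-abelian targets, such as self-maps of the first Heisenberg group. Nor do we have a description of the non-differentiability sets when $m<r$.

## Appendix A. Proofs

### A.1. Proof for Section 3

We use one classical fact about the convolution $u*v(x):=\int u(y)v(y^{-1}x)\,dy$. There are locally integrable functions $\Gamma_1,\dots,\Gamma_r$ such that
$$\psi=\sum_i(X_i\psi)*\Gamma_i\quad\text{for all }\psi\in C_c^\infty(\mathbb G),\tag{12}$$
and such that each operator $\psi\mapsto(X_l\psi)*\Gamma_i$ is of weak type $(1,1)$.

For $Q\ge3$, the $\Gamma_i$ are the right-invariant horizontal derivatives of Folland's fundamental solution of $\sum_iX_i^2$. The operators in question are convolutions with kernels of type zero. They are bounded on $L^2$ [8], and of weak type $(1,1)$ by Calderón–Zygmund theory [5]. For $Q\le2$, the group is $\mathbb R$ or $\mathbb R^2$, and $\Gamma_i$ is a multiple of $x_i/|x|^Q$.

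**Proof of Theorem 2.** Suppose that the statement fails. The image of $|T|$ restricted to $E$ under $\vec T$ then has an invertible matrix $M_0$ in its support. The measure $M_0^{-1}T$ is again a flux.

Fix $\epsilon\in(0,1)$. Choose a compact set $F\subseteq E$ with $|T|(F)>0$ on which $|M_0^{-1}\vec T-I|\le\epsilon$, and let $\nu$ be the restriction of $|T|$ to $F$. Multiply $M_0^{-1}T$ by a smooth cut-off function that equals one on $F$ and is supported sufficiently near $F$. This gives a flux $T'=I\nu+R$ with $|R|(\mathbb G)\le2\epsilon\nu(\mathbb G)$.

For small $\rho$, the measure $\omega:=\nu+|R|/\epsilon+\rho|\operatorname{div}T'|$ has mass at most $4\nu(\mathbb G)$. By Fubini's theorem,
$$\int\omega(B(x,2\rho))\,dx\le2^{Q+2}\int\nu(B(x,\rho))\,dx.$$
So some ball $B$ of radius $\rho$ has $\nu(B)>0$ and $\omega(2B)\le2^{Q+2}\nu(B)$.

Push $T'$ forward by the left translation and dilation that take $B$ to $B(0,1)$. Its divergence acquires a factor $\rho$. Then multiply by a fixed cut-off function that equals one on $B(0,1)$ and is supported in $B(0,2)$, and normalise.

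Doing this for a sequence $\epsilon\to0$, we obtain fluxes $I\nu_k+R_k$ supported in $B(0,2)$. Here each $\nu_k$ is a probability measure on a compact null set, $|R_k|(\mathbb G)\to0$, and the divergences $\sigma_k$ have bounded mass.

Averaging left translates commutes with the divergence. After mollifying at sufficiently small scales, we may therefore assume that $\nu_k$, $R_k$ and $\sigma_k$ are smooth functions supported in $B(0,3)$, and that $\operatorname{vol}\{\nu_k\ne0\}\to0$. Since $X_i\nu_k=\sigma_{k,i}-\sum_lX_lR_{k,il}$, Equation (12) gives $\nu_k=g_k-z_k$, where
$$g_k:=\sum_i\sigma_{k,i}*\Gamma_i,\qquad z_k:=\sum_{i,l}(X_lR_{k,il})*\Gamma_i.$$

By the weak type estimate, $z_k\to0$ in measure. Since $\nu_k\to0$ in measure, so does $g_k$. The left translates of $\Gamma_i$ by elements of $\overline B(0,3)$ form a compact subset of $L^1(B(0,4))$, and its closed absolutely convex hull is compact too. Thus $(g_k)$ is precompact in $L^1(B(0,4))$, and so tends to zero there.

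Take $\psi\in C_c^\infty(B(0,4))$ equal to one on $B(0,3)$. The functions $\psi_i(y):=\int\psi(yx)\Gamma_i(x)\,dx$ are smooth, and hence
$$\int\psi z_k=-\sum_{i,l}\int R_{k,il}\,X_l\psi_i\longrightarrow0.$$
It follows that $1=\int\psi\nu_k\to0$, a contradiction. ∎

### A.2. Proofs for Section 5

**Lemma 17.** *Let $\tau$ be a tolerance on an open set $W$.*

(i) *If $(v,U)$ is an $\epsilon$-hedge, $W\subseteq U$ and $\tau\le\delta$, then there is an $(\epsilon+\delta)$-hedge $(v',U)$ with $v'$ smooth on $W$ and $|v'-v|\le\tau$.*

(ii) *If $Z\subseteq W$ is null and $\epsilon>0$, then there is an $\epsilon$-hedge $(z,O)$ with $Z\subseteq O\subseteq W$ and $|z|\le\tau$. If $Z$ has everywhere differentiable $\delta$-hedges for all $\delta>0$, then $z$ can be taken differentiable at every point of $W$.*

**Proof.** Let $(\phi_p)$ be a smooth, locally finite partition of unity on $W$, with compact supports $C_p\subseteq W$.

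For (i), apply Lemma 1 with $u=v$. Take each $w_p$ to be a mollification of $v$ so fine that (1) holds and $Dw_p\in K^\epsilon$ on $C_p$.

For (ii), apply Lemma 1 with $u=0$ and tolerance $\min\{\tau,\epsilon/2\}$. By Theorem 8, we can choose $(\epsilon/2)$-hedges $(w_p,U_p)$ for $Z$ that are small enough for (1). Put
$$z:=\sum_p\phi_pw_p,\qquad O:=W\setminus\bigcup_p(C_p\setminus U_p).$$
By local finiteness, $O$ is open, and $z$ is differentiable on $W$ whenever all the $w_p$ are. ∎

Call a hedge $(u,U)$ *regular* if $u$ is differentiable at every point of $U$.

**Lemma 18.** *Let $(u,U)$ be a regular $\epsilon$-hedge, let $Z$ be a null subset of an open set $W$, and let $\delta\in(0,1)$. There is a regular $(\epsilon+\delta)$-hedge $(v,V)$ with*
$$U\cup Z\subseteq V\subseteq U\cup W\quad\text{and}\quad|v-u|\le\delta d_W^2.$$

**Proof.** Put $\delta':=\delta/5$, and let $u_p$ be mollifications that converge to $u$. Fix $p$, and let $P(x)$ be the point of $L$ nearest to $Du_p(x)$. Then $P$ is continuous and $|Du_p-P|\le\epsilon$.

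Choose a smooth $\alpha\colon\mathbb G\to[0,1]$ within $\delta'$ of $1-\operatorname{tr}P$. By Lemma 17(ii), there is a $\delta'$-hedge $(z,U_p)$ for $Z$ with $(1+|D\alpha|)|z|\le\delta'/p$. Put $w_p:=u_p+\alpha z$.

At a.e. point, $Dw_p$ is within $\epsilon+3\delta'$ of a matrix
$$P+(1-\operatorname{tr}P)P',$$
where $P'\in L$, and $P'\in K$ on $U_p$. This matrix belongs to $L$, and it belongs to $K$ when $P'$ does. So the pairs $(w_p,U_p)$ are $(\epsilon+3\delta')$-hedges for $Z$, and $w_p\to u$ locally uniformly.

Lemma 5 gives an $(\epsilon+4\delta')$-hedge $(v_0,V)$ with $U\cup Z\subseteq V\subseteq U\cup W$ and $|v_0-u|\le\delta'd_W^2$. Apply Lemma 17(i) on $V\cap W$, with tolerance $\delta'd_{V\cap W}^2$, to obtain $v$. This map is smooth on $V\cap W$. By L5, it is also differentiable on $V\setminus W\subseteq U$. ∎

**Proof of Proposition 9.** We first construct, for any $\delta\in(0,1)$, an everywhere differentiable $\delta$-hedge for $E$.

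To each finite binary word $\sigma$ we attach a regular hedge $(v_\sigma,U_\sigma)$ and an open set $W_\sigma\supseteq U_\sigma\cup N(v_\sigma)$. For the empty word, take a regular $(\delta/2)$-hedge for $E$, which exists by Theorem 8 and Lemma 17(i), and put $W_\varnothing:=\mathbb G$.

Suppose that $\sigma$ has length $k$. The null set $N(v_\sigma)$ is disjoint from $U_\sigma$, so it lies in the open set
$$W':=W_\sigma\cap\{d_{U_\sigma}<2^{-k}\}.$$
Apply Lemma 18 to $(v_\sigma,U_\sigma)$, $N(v_\sigma)$ and $W'$, with error $2^{-k-2}\delta$, and call the result $(v,V)$. Define
$$(v_{\sigma0},U_{\sigma0},W_{\sigma0}):=(v_\sigma,U_\sigma,V),\qquad(v_{\sigma1},U_{\sigma1},W_{\sigma1}):=(v,V,W_\sigma).$$
The required inclusions hold, since $N(v)\subseteq W'$ by L5.

Along any branch, the sets $U_\sigma$ increase and the sets $W_\sigma$ decrease. Moreover, $W_\sigma\setminus U_\sigma$ is the disjoint union of the corresponding sets for $\sigma0$ and $\sigma1$. For each infinite binary sequence $\omega$, the maps $v_{\omega|k}$ converge to a map $v_\omega$, uniformly on $\mathbb G$ and uniformly in $\omega$.

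Fix $x\in\mathbb G$. By the disjointness, at most one $\omega$ has $x\in W_{\omega|k}\setminus U_{\omega|k}$ for all $k$. Every other $\omega$ has an initial word $\sigma$ of one of two kinds.

- If $x\notin W_\sigma$, then $v_\sigma$ is differentiable at $x$ and $|v_\omega-v_\sigma|\le d_{W_\sigma}^2$.
- If $x\in U_\sigma$, choose $k$ at least the length of $\sigma$ with $2^{-k}<d_{U_\sigma}(x)$. Then $v_\omega=v_{\omega|k}$ on the neighbourhood $\{d_{U_\sigma}>2^{-k}\}$ of $x$, and $v_{\omega|k}$ is differentiable at $x$.

In both cases, $v_\omega$ is differentiable at $x$.

Let $\bar v$ be the average of the maps $v_\omega$ with respect to fair coin tossing. These maps are uniformly Lipschitz, and at any given point almost all of them are differentiable. By dominated convergence, $\bar v$ is differentiable everywhere. It is also the uniform limit of the averages of $v_\sigma$ over words of length $k$. By convexity and L4, $(\bar v,U_\varnothing)$ is a $\delta$-hedge for $E$.

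Now Lemma 17(ii), with tolerance $\min\{\tau/2,d_W^2\}$, gives an $(\epsilon/2)$-hedge $(z_0,O)$ with $E\subseteq O\subseteq W$. By L5, $z_0$ is differentiable everywhere. Finally, apply Lemma 17(i) on $O$, with tolerance $\min\{\tau/2,\frac\epsilon2d_O^2\}$. The resulting map $z$ satisfies $|z|\le\tau$, is smooth on $O$, and is differentiable elsewhere by L5. ∎

**Proof of Lemma 10.** For (i), convexity lets us assume that $P$ is an orthogonal projection, possibly zero. Put $C:=I-AA^T$, so that $0\le C\le I$. The matrix $A':=A+S(A,Y)P$ equals $A(I-P)+CYP$. Therefore
$$A'A'^T=A(I-P)A^T+CYPY^TC\le AA^T+C^2\le I.$$

For (ii), write $A=HR$ with $H$ symmetric, $0\le H\le I$, and $R$ orthogonal. Then $S(A,-R)=-(I+H-H^2)R$, and $I+H-H^2\ge I$. Hence
$$|S(A,-R)P|\ge|P|\ge r^{-1/2}\quad\text{for all }P\in K.$$
With $R$ fixed, half this lower bound persists on a neighbourhood of $A$. Cover the compact set $\mathcal B$ by finitely many such neighbourhoods. Then take $c_0\le\frac12r^{-1/2}$ so small that every closed ball of radius $c_0$ centred in $\mathcal B$ lies in one of them. ∎

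### A.3. Proofs for Section 6

**Proof of Lemma 13.** Choose $J\in\mathbb N$ with $2^{-J}\le\eta$, and $a\in(0,1/2]$ with $(4J+8\pi)a\le\eta$. Put
$$w_n^\eta(t):=\prod_{k=0}^{n-1}\big(1+a\cos(2\pi2^kt)\big).$$
By the ergodic theorem for the doubling map, $n^{-1}\log w_n^\eta$ converges a.e. to $\int_0^1\log(1+a\cos2\pi t)\,dt$. This integral is negative by Jensen's inequality, so $w_n^\eta\to0$ a.e.

Let $I$ be an interval of length $\ell$, and let $p$ be the product of the factors with $2^k\ell\ge2^J$. It has a period of at most $\eta\ell$. Its mean is one, because no non-empty signed sum of distinct powers of two vanishes.

There are at most $J$ factors with $1\le2^k\ell<2^J$, and the logarithm of each has oscillation at most $4a$. The logarithms of the factors with $2^k\ell<1$ have total oscillation on $I$ at most $\sum4\pi a2^k\ell\le8\pi a$. Thus $\log(w_n^\eta/p)$ has oscillation at most $\eta$ on $I$, which proves flatness.

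Finally, the number of factors in $w_n^\eta/p$ is bounded independently of $n$, and each is at least $1/2$. Since $\int_Ip\ge\ell/2$, the lower bound on $\int_Iw_n^\eta$ follows. ∎

**Proof of Lemma 14.** Suppose that there are counterexamples $\mu_k$, $B_k$, $\kappa_k$, $f_k$ with $\eta_k\to0$. Flatness is preserved by affine changes of variable and by multiplication by positive constants. After a left translation and a dilation, we may therefore assume that every $B_k$ is $B:=B(0,1)$. We may also assume that the constant $c$ in the definition of flatness on $[-3,3]$ is one.

The weights then converge to Lebesgue measure against continuous functions with compact support in $(-3,3)$. By Fubini's theorem, $\mu_k\to\operatorname{vol}$ against $C_c(B(0,3))$. Spheres are null, by the formula for the volume of balls. Hence $\mu_k(\kappa B)\to\kappa^Q\operatorname{vol}B$, and by monotonicity this convergence is uniform for $\kappa\in[1,2]$. So (5) holds for large $k$.

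For (6), we may assume that $f_k(0)=0$ and that $f_k$ converges uniformly on $B$. The horizontal gradient of the density of $\mu_k$ is everywhere a multiple of $\xi$, and $M\xi=0$. For $\psi\in C_c^\infty(B;[0,1])$, integration by parts therefore gives
$$\int\psi\langle M,Df_k\rangle\,d\mu_k=-\sum_{i,l}M_{il}\int f_{k,i}\,X_l\psi\,d\mu_k.$$
The same identity holds with Haar measure in place of $\mu_k$, and the two right-hand sides have the same limit. It follows that
$$\limsup_k\Big|\int_B\langle M,Df_k\rangle\,d(\mu_k-\operatorname{vol})\Big|\le2\sqrt r\,|M|\int_B(1-\psi)\,d\operatorname{vol}.$$
The right-hand side can be made arbitrarily small. Since $\mu_k(B)\to\operatorname{vol}B$, (6) also holds for large $k$, a contradiction. ∎
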